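# Nearly Coulomb decay does not preserve absolutely continuous spectrum in dimensions two and higher

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge2$ there are smooth real potentials with $V(x)=o\big(|x|^{-1}(\log\log|x|)^3\big)$ for which $-\Delta+V$ has no absolutely continuous spectrum. Such potentials are Baire generic. This disproves the pointwise form of Simon's conjecture for every exponent below $1$. It also identifies the critical exponent for the persistence of absolutely continuous spectrum in the pointwise scale, in Simon's weighted $L^2$ scale, and, for $n\ge3$, in the $L^q$ scale.

## 1. Introduction

Let $H_V=-\Delta+V$ on $L^2(\mathbb R^n)$, with $V$ real. Estimates for the Helmholtz equation are the standard route to absolutely continuous (a.c.) spectrum. They show that the positive spectrum is purely a.c. if $|V|\le C(1+|x|)^{-\gamma}$ with $\gamma>1$ [A]. The same holds if $n\geq 3$ and $V\in L^{(n+1)/2}$ [IS, KT], and Goldberg [G] obtains this from his $L^p\to L^2$ Helmholtz estimate. We determine how much decay is needed for any a.c. spectrum to survive.

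### Previous results

- For $n=1$, the a.c. spectrum survives if $\gamma>1/2$ [CK, R], and even if $V\in L^2$ [DK]. It can disappear if $\gamma\le1/2$ [KU]. Radial potentials carry these counterexamples to all dimensions.
- Simon [S2] conjectured that for $n\ge2$ it survives whenever $\int|x|^{1-n}V^2\,dx<\infty$, and in particular whenever $\gamma>1/2$. For $n=3$ and $\gamma>1/2$, this was proved under additional oscillation or angular regularity hypotheses [D1, P]. Denisov's survey [D2] notes that without extra hypotheses nothing was known, even for $\gamma$ close to $1$.
- Becker and Yang [BY] recently disproved the integral form of the conjecture. For each $0\le\sigma<1/3$ they construct a bounded $V\ge0$ with $\int|x|^{1-n+\sigma}V^2\,dx<\infty$ and pure point spectrum. They use strong barriers on thin sets, and their theorem gives no pointwise decay.

To my knowledge, the pointwise problem was open for every $\gamma\in(1/2,1]$.

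### New results

Let
$$w(x)=\frac{(\log\log(20+|x|))^3}{1+|x|}.$$
Let $X$ be the Banach space of real continuous $V$ with $V/w\to0$ at infinity, normed by $\sup|V|/w$.

**Theorem 1.** *Let $n\ge2$. For all $V$ in a dense $G_\delta$ subset of $X$, the operator $H_V$ has no absolutely continuous spectrum and no positive eigenvalues. Thus its spectrum contains $(0,\infty)$ and is purely singular continuous there.*

*The same holds with $X$ replaced by the Fréchet space $X\cap C^\infty(\mathbb R^n)$, or by real $L^q(\mathbb R^n)$ with $n<q<\infty$.*

**Corollary 2.** *For bounded real potentials in dimension $n\ge2$, the following table holds. Its last column is new.*

| Condition on $V$ | Always $\sigma_{ac}\supset[0,\infty)$ | $\sigma_{ac}=\emptyset$ was known to occur | $\sigma_{ac}=\emptyset$ occurs |
|---|---|---|---|
| $V=O(\lvert x\rvert^{-\gamma})$ | $\gamma>1$ | $\gamma\le1/2$ | every $\gamma<1$ |
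| $V\in L^q$ | $q<n$ (for $n\ge3$) | $q>2n$ | every $q>n$ |
| $\int\lvert x\rvert^{1-n+\sigma}V^2<\infty$, $\sigma\ge 0$ | $\sigma>1$ | $\sigma<1/3$ | every $\sigma<1$ |

*Proof.* The last column follows from Theorem 1. The second column is the classical Cook–Kuroda argument. In each case
$$\|V\|_{L^2(\tau\le|x|\le2\tau)}\le C\tau^{n/2-1-\epsilon}\qquad(\tau\geq1)$$
for some $\epsilon>0$. By stationary phase, $\|Ve^{i\tau\Delta}u\|_2$ is then integrable in $\tau$ whenever $\hat u\in C_c^\infty(\mathbb R^n\setminus0)$. Hence the wave operators exist. ∎

The endpoints $\gamma=1$, $q=n$ and $\sigma=1$ are not settled here. Nor do we produce pure point spectrum, as [BY] does.

### The idea

We build an almost perfect mirror, for a whole interval of energies, out of a very weak potential.

An outgoing wave is cut at radius $R$ into beams of width about $R^{1/2}$. Each beam is turned into a transverse standing wave of frequency $\kappa\approx R^{-1/2}$, independent of the energy. An oscillating potential of amplitude $\kappa/(\text{width})$ confines such a wave. We let the width grow linearly, so the amplitude is about $1/|x|$.

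The fringes of this potential converge to a very distant point. The beam has large angular momentum about that point, so it is reflected by the *centrifugal* barrier, which costs no potential.

The transverse profile is a variant of the von Neumann–Wigner ansatz [NW]. Slowly widening channels were used by Yafaev [Y1], and [BY] captures waves in an array of angular wells. The category argument follows Simon [S1].

## 2. Approximate solutions and the functional calculus

Fix a compact interval $\Lambda\subset(0,\infty)$ and write $E=k^2$ with $k>0$. A *family* is a function $E\mapsto f(E)\in L^2(\mathbb R^n)$ supported in $\Lambda$. Put $\|f\|_*^2=\int\|f(E)\|^2dE$. For a self-adjoint operator $H$ and a $C^1$ family $f$, define
$$\hat f(\tau)=\frac1{2\pi}\int e^{-i\tau E}f(E)\,dE,\qquad \Gamma f=\int e^{i\tau H}\hat f(\tau)\,d\tau .$$
Fourier inversion and the convolution theorem give
$$\Gamma(b\phi)=b(H)\phi,\qquad \Gamma(mf)=m(H)\Gamma f \tag{1}$$
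for $\phi\in L^2$ and smooth compactly supported scalar functions $b,m$. Smooth unimodular functions on $\Lambda$ will be extended to $C_c^\infty(\mathbb R)$ with modulus at most $1$.

**Lemma 3.** *If $f$ is a $C^1$ family and $U\in L^2(\Lambda;\operatorname{Dom}H)$, then, with an absolute constant $C$,*
$$\|\Gamma f\|^2\le C\big(\|\partial_Ef\|_*+\|U\|_*\big)\,\|f-(H-E)U\|_* . \tag{2}$$

*Proof.* Let $e=f-(H-E)U$. Then
$$e^{i\tau H}\hat f=e^{i\tau H}\hat e-i\partial_\tau(e^{i\tau H}\hat U).$$
Take $\zeta\in C_c^\infty(\mathbb R)$ equal to $1$ on $[-1,1]$. Split the integral defining $\Gamma f$ using $\zeta(\tau/N)$ and $1-\zeta(\tau/N)$. In the first part, insert the identity and integrate by parts. Cauchy–Schwarz and Plancherel, applied to both parts, give
$$\|\Gamma f\|\le CN^{1/2}\|e\|_*+CN^{-1/2}\big(\|U\|_*+\|\partial_Ef\|_*\big).$$
Optimize over $N>0$. ∎

In particular, $\Gamma f=0$ if $f=(H-E)U$. Taking $U=0$ and using (1), we also get, for every smooth real function $\varphi(E)$,
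$$\|\Gamma f\|^2\le C\|f\|_*\,\|\partial_E(e^{-i\varphi}f)\|_* . \tag{3}$$

### Scattering by a compactly supported potential

Fix a real $V_0\in C_c^\infty(\mathbb R^n)$ and write $\omega=x/|x|$. We use the following standard facts [M, Y2].

- $H_{V_0}$ has no positive eigenvalues.
- For $\phi\in C_c^\infty$, the outgoing solution of $(H_{V_0}-E)u=\phi$ satisfies
$$u=|x|^{-(n-1)/2}\big(e^{ik|x|}g^\phi_E(\omega)+O(|x|^{-1})\big),$$
where $g^\phi$ is smooth in $(E,\omega)$.
- For $g\in C^\infty(S^{n-1})$, there is a solution of $(H_{V_0}-E)u=0$ with
$$u=|x|^{-(n-1)/2}\big(e^{-ik|x|}g+e^{ik|x|}S_Eg+O(|x|^{-1})\big).$$
The operator $S_E$ is unitary on $L^2(S^{n-1})$. It is the sum of $g\mapsto i^{1-n}g(-\,\cdot)$ and an integral operator with kernel smooth in $(E,\omega,\tilde\omega)$.

These solutions depend continuously on $E$. The expansions may be differentiated in $|x|$, and they are uniform for $E\in\Lambda$ and for $g$ in bounded subsets of $C^\infty$.

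Fix a smooth $\theta:\mathbb R\to[0,1]$ with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. For large $R$, put
$$\ell=R^{2/3},\qquad \theta_0(t)=\theta\big((t-R)/\ell\big).$$
A *profile* is a function $g\in C_c^\infty(\operatorname{int}\Lambda\times S^{n-1})$, and $Sg$ denotes the profile $S_Eg_E$. Define
$$f^\pm[g]=\mp2ik\,\theta_0'(|x|)\,|x|^{-(n-1)/2}e^{\pm ik|x|}g_E(\omega),\qquad \Psi^\pm[g]=\Gamma f^\pm[g].$$

From now on $H=H_{V_0}+W$, where $W$ is real, bounded, and zero on $|x|\le R+2\ell$. The symbol $o(1)$ refers to $R\to\infty$.

**Lemma 4.** *Fix a profile $g$, a function $\phi\in C_c^\infty(\mathbb R^n)$, and $b\in C_c^\infty(\operatorname{int}\Lambda)$. Uniformly in $W$,*
$$\|\Psi^\pm[g]\|\le C_\Lambda\|g\|_{L^2(dE\,d\omega)}+o(1), \tag{4}$$
$$\|\Psi^-[g]+\Psi^+[Sg]\|=o(1), \tag{5}$$
$$\|b(H)\phi-\Psi^+[bg^\phi]\|=o(1). \tag{6}$$

*Proof.* We have
$$\|f^\pm[g]\|_*\le C_\Lambda\ell^{-1/2}\|g\|_2,\qquad \|\partial_E(e^{\mp ikR}f^\pm[g])\|_*\le C_\Lambda\big(\ell^{1/2}\|g\|_2+\ell^{-1/2}\|\partial_Eg\|_2\big).$$
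So (4) follows from (3).

For (5), let $u$ be the solution with incoming profile $g$, and set $U=(\theta_0(|x|)-1)u$. Then $(H-E)U=[-\Delta,\theta_0]u$. This differs from $f=f^-[g]+f^+[Sg]$ by $O(\ell^{-3/2})$ in the norm $\|\cdot\|_*$. Moreover $\|U\|_*=O(R^{1/2})$ and $\|\partial_Ef\|_*=O(R\ell^{-1/2})$. By (2),
$$\|\Gamma f\|^2=O(R\ell^{-2})=o(1).$$

For (6), repeat this with the outgoing solution of $(H_{V_0}-E)u=b(E)\phi$ and with $f=f^+[bg^\phi]-b\phi$. Then use (1). ∎

The main work is the following proposition, proved in Sections 4 and 5.

**Proposition 5 (a weak mirror).** *Fix a sufficiently small $\eta>0$. For every large $R$ there are a real $W\in C_c^\infty(\mathbb R^n)$, vanishing on $|x|\le R+2\ell$, and a real $\Theta\in C^\infty(\Lambda)$ such that:*

1. *$\|W\|_X=o(1)$.*
2. *$d\Theta/dk=R_1(1+o(1))$ uniformly on $\Lambda$, for a number $R_1=R_1(R)\to\infty$.*
3. *With $m=e^{2i\Theta}$, every profile $g$ satisfies*
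$$\|\Psi^+[g]+m(H)\Psi^-[g]\|\le C_g\eta^{1/4}+o(1), \tag{7}$$
*where $C_g$ is independent of $\eta$ and $R$.*

## 3. Proof of Theorem 1

Let $\phi\in C_c^\infty$, let $I\subset(0,\infty)$ be a compact interval, and let $\epsilon_0>0$. Define $\mathcal O(\phi,I,\epsilon_0)$ to be the set of $V$ for which some nonnegative $\Xi\in C_c(\mathbb R)$ satisfies
$$\langle\Xi(H_V)\phi,\phi\rangle<\epsilon_0,\qquad |\{E\in I:\Xi(E)<1\}|<\epsilon_0 . \tag{8}$$
In each of the three spaces of the theorem, $V\mapsto H_V$ is norm resolvent continuous. So this set is open.

**Density.** Since $C_c^\infty$ is dense in each space, it suffices to approximate a given $V_0\in C_c^\infty$. Choose $\Lambda$ with $I\subset\operatorname{int}\Lambda$, and let $\epsilon>0$.

The operator $S_E^4-1$ is compact, so the unitary operator $S_E^4$ has an orthonormal eigenbasis. By Dirichlet's simultaneous approximation theorem, for each $E$ there is $j\ge1$ with $\|S_E^jg_E^\phi-g_E^\phi\|<\epsilon$. This inequality persists in a neighbourhood of $E$.

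By compactness, there are finitely many real $b_i\in C_c^\infty(\operatorname{int}\Lambda)$ and integers $j_i\ge1$ such that
$$\sum_i b_i^2\le1,\qquad \sum_i b_i^2=1\text{ on }I,\qquad \|S_E^{j_i}g_E^\phi-g_E^\phi\|\le\epsilon\text{ on }\operatorname{supp}b_i .$$
These choices do not depend on $\eta$ or $R$.

Take $W$ from Proposition 5. By (5) and (7), every profile $g$ satisfies
$$\|\Psi^+[g]-m(H)\Psi^+[Sg]\|\le C_g\eta^{1/4}+o(1).$$
Apply this to $g=b_iS^jg^\phi$ for $0\le j<j_i$, and then use (4) and (6). We obtain
$$\|(1-m(H)^{j_i})b_i(H)\phi\|\le C_\Lambda\epsilon\|b_i\|_2+C'\eta^{1/4}+o(1),$$
with $C'$ independent of $\eta$ and $R$. Set
$$\Xi=\epsilon^{-1}\sum_i|1-m^{j_i}|^2b_i^2 .$$
If we take $\eta$ small and then $R$ large, we get $\langle\Xi(H)\phi,\phi\rangle\le C_\Lambda\epsilon$.

Let $Z_i=\{E\in\Lambda:|1-m^{j_i}|^2<2\epsilon\}$. If $E\in I$ and $\Xi(E)<1$, then $\sum_i b_i^2\mathbf 1_{Z_i}\ge1/2$ at $E$. By part 2 of Proposition 5, each $m^{j_i}$ becomes equidistributed on the circle, on every subinterval of $\Lambda$. Hence
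$$|\{E\in I:\Xi<1\}|\le2\sum_i\int_{Z_i}b_i^2\,dE\le C_\Lambda\sqrt\epsilon+o(1).$$

So for $\epsilon$ small, $\eta$ small and all large $R$, we have $V_0+W\in\mathcal O(\phi,I,\epsilon_0)$. Also $W\to0$ in $X$ as $R\to\infty$. Therefore $W\to0$ in $L^q$ for $q>n$, and in $X\cap C^\infty$ because its support moves off to infinity. This proves density.

**Conclusion.** Intersect the sets $\mathcal O(\phi,I,\epsilon_0)$ over a countable $L^2$-dense set of $\phi$, intervals $I$ with rational endpoints, and rational $\epsilon_0$. The result is a dense $G_\delta$ set. Let $V$ belong to it, and let $\mu_{V,\phi}$ be the spectral measure of one of these $\phi$.

Suppose the a.c. density of $\mu_{V,\phi}$ is at least $c>0$ on a set $B\subset I$. Then (8) gives $c(|B|-\epsilon_0)<\epsilon_0$ for all rational $\epsilon_0>0$, so $|B|=0$. Thus there is no a.c. spectrum in $(0,\infty)$. Since $V$ is relatively compact, $\sigma_{ess}(H_V)=[0,\infty)$, and so there is no a.c. spectrum at all.

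Finally, consider the set of $V$ for which $\mu_{V,\phi}$ has an atom of mass at least $\epsilon_0$ in $I$. It is closed, by weak continuity of spectral measures. It contains no $V\in C_c^\infty$, so it is nowhere dense. Removing countably many such sets excludes positive eigenvalues. ∎

## 4. An expanding transverse mode

In this section constants may depend on $\eta$. For $|s|<1$, let
$$G(s)=\exp\big(-\eta^4(1-s^2)^{-3}\big),\qquad \mu=G'/G,$$
and let $G=0$ elsewhere. For $\xi\in\mathbb R$ and $D\ge\eta$, put
$$P(\xi)=\xi+\sin\xi\cos\xi,\qquad s=P(\xi)/D .$$
The function $P$ is odd and strictly increasing, with $P'=2\cos^2\xi$. It satisfies
$$|\xi|/2\le|P(\xi)|\le2|\xi|,\qquad P(\xi)=2\xi+O(\xi^3). \tag{9}$$
Define
$$Q(D,\xi)=-\frac{8\sin\xi\cos\xi}{D}\,\frac{G'(s)}{G(s)}+\frac{4\cos^4\xi}{D^2}\,\frac{G''(s)}{G(s)}$$
for $|s|<1$, and $Q=0$ otherwise. For $|s|<1$,
$$|Q|\le CD^{-1}(1-s^2)^{-8}. \tag{10}$$
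Set
$$\chi(D,\xi)=D^{-1/2}G(s)\cos\xi,\qquad \mathcal L_a=-\partial_\xi^2-1+Q-2ia\,\partial_D .$$
Direct differentiation gives $\mathcal L_0\chi=0$. The parameter $a$ will measure the speed at which the width $D$ grows.

**Lemma 6.** *There is a smooth function $A(D,a,\xi)$, defined for $D\ge\eta$ and $|a|\le1/2$ and supported in $|s|\le1$, such that $A|_{a=0}=\chi$ and*
$$|(D\partial_D)^i\partial_a^jA|+D\,|Q\,\partial_a^jA|\le C_{ij}D^{-1/2}G(s)^{1/2}\qquad(i,j\geq0), \tag{11}$$
$$|\partial_a^j(\mathcal L_aA)|\le C|a|^{2-j}D^{-5/2}\qquad(j=0,1). \tag{12}$$

*Proof.* Call a smooth function on $(-1,1)\times[-\frac12,\frac12]$ *flat* if each of its derivatives in $(s,a)$, including the function itself, is $O((1-s^2)^{-N}G(s))$ for some $N$. Flat functions extend smoothly by zero and are $O(G^{1/2})$. They remain flat after differentiation, and after multiplication by $\mu$ or $G''/G$.

Write $\mathcal R$ for any polynomial in $D^{-1},\cos\xi,\sin\xi$ with flat coefficients. Primes denote $s$-derivatives.

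Let $F,K$ be flat. Using $\partial_\xi s=2\cos^2\xi/D$, we compute
$$\mathcal L_0(F\cos\xi)=\frac2D(\sin\xi+\sin3\xi)(F'-\mu F)+D^{-2}\mathcal R,$$
$$\mathcal L_0(K\sin\xi)=-\frac2D(K'+\mu K)\cos\xi-\frac2D(K'-\mu K)\cos3\xi+D^{-2}\mathcal R .$$
The operator $-\partial_\xi^2-1$ multiplies $\sin3\xi$ and $\cos3\xi$ by $8$. We therefore cancel the third harmonics by taking
$$A=D^{-1/2}\Big[F\cos\xi+iK\sin\xi-\frac{(F'-\mu F)\sin3\xi-i(K'-\mu K)\cos3\xi}{4D}\Big].$$
This gives
$$D^{3/2}\mathcal L_aA=2\sin\xi\,\big[F'-\mu F-a(\tfrac12K+sK')\big]-2i\cos\xi\,\big[K'+\mu K-a(\tfrac12F+sF')\big]+D^{-1}\mathcal R .$$
Both brackets vanish if we choose
$$F\pm K=(1\mp as)^{-1/2}Z,\qquad Z(s,a)=G(0)\exp\int_0^s\frac{\mu(u)\,du}{\sqrt{1-a^2u^2}} .$$
Indeed, their sum and difference both reduce to the equation $\sqrt{1-a^2s^2}\,Z'=\mu Z$.

Since $u\mu(u)\le0$, we have $0<Z\le G$. Each derivative of $\log Z$ is bounded by a power of $(1-s^2)^{-1}$. Hence $Z$, $F$ and $K$ are flat. This proves (11), and shows that $\mathcal L_aA=D^{-5/2}\mathcal R$.

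By Taylor's theorem, (12) follows once we show that $\mathcal L_aA$ and its first $a$-derivative vanish at $a=0$. At $a=0$ we have
$$F=G,\qquad K=0,\qquad \partial_aF=0,\qquad \partial_aK=sG/2 .$$
Thus $A=\chi$ there, and $\mathcal L_0\chi=0$. Moreover, where $\chi\neq0$,
$$\partial_aA|_{a=0}=\chi Y,\qquad Y=\frac iD\Big(\frac{\xi\tan\xi}2+\frac18\Big).$$
Since $\partial_\xi(\xi\tan\xi)=P(\xi)/\cos^2\xi$, we get
$$\chi\,\mathcal L_0(\chi Y)=-\partial_\xi(\chi^2\partial_\xi Y)=-\frac{i\cos^2\xi}{D^2}(sG^2)'=i\,\partial_D(\chi^2).$$
So $\mathcal L_0(\partial_aA|_{a=0})=2i\partial_D\chi$ where $\chi\ne0$, and hence everywhere by continuity. This is the required vanishing. ∎

## 5. Proof of Proposition 5

Constants $C$ may now depend on $\Lambda$, $\eta$ and $g$, but not on $R$. Constants written $C_g$ are also independent of $\eta$.

### Step 1. The channels and the potential

Let $k_+=\max_\Lambda k$, and set
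$$\delta=(\log\log R)^{-1/10},\quad \kappa=(\delta R)^{-1/2},\quad R_1=\exp\exp(R^{10}),\quad L=\kappa R_1,\quad r_*=\frac{L}{8k_+}.$$
Then $\delta\to0$, $\ell\kappa^2\to0$ and $\kappa R\to\infty$.

Fix a smooth function $\psi$ with $0\le\psi'\le1$, such that $\psi(u)=u$ for $u\le1/4$ and $\psi$ is constant for $u\ge1/2$. For $R\le t\le R_1$, put
$$D(t)=\frac{\eta}{10R}\big(9R+R_1\psi(t/R_1)\big).$$
Then $D(R)=\eta$, $D(t)\asymp t/R$, and $D$ is constant for $t\ge R_1/2$.

Write $x=(x_1,\rho\omega')$ with $\rho>0$ and $\omega'\in S^{n-2}$. For $n=2$ this means $\omega'=\pm1$ and $\Delta_{\omega'}=0$. We work in the half-plane of points
$$z=(x_1,\rho)=|x|(\cos\alpha,\sin\alpha).$$
Let $\{\alpha_\nu\}$ be a maximal arithmetic progression in $[\eta,\pi-\eta]$ with step $(1+\eta)\eta/(\kappa R)$, and let $e_\nu=(\cos\alpha_\nu,\sin\alpha_\nu)$.

For each $\nu$, take polar coordinates $(r,\beta)$ in the $z$-plane centred at the distant point $R_1e_\nu$, with $\beta=0$ pointing towards the origin. Put
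$$t=R_1-r,\qquad \xi=L\beta,\qquad M(t)=L^2/r^2,\qquad s=P(\xi)/D(t).$$
The $\nu$-th *channel* is the set where $(t,\xi)$ lies in
$$\Omega=\{R\le t\le R_1-r_*,\ |s|\le1\}.$$
Since $z\cdot e_\nu=R_1-r\cos\beta\geq t$ and $|z\cdot e_\nu^\perp|=r|\sin\beta|\le|\xi|/\kappa$, the cosine rule and these formulas give
$$|\alpha-\alpha_\nu|\le\frac{|\xi|}{\kappa t},\qquad t^2\le|x|^2\le t^2+\frac{\xi^2}{\kappa^2}. \tag{13}$$

*The channels are disjoint.* For $t\le10R$ we have $D\le\min(2\eta,\eta t/R)$, so (9) gives $|\xi|\le(1+O(\eta^2))\eta t/(2R)$, with an absolute implied constant. For $t\ge10R$ we have $|\xi|\le2D\le0.38\,\eta t/R$. In both cases $|\alpha-\alpha_\nu|$ is less than half the step, provided $\eta$ is small. It also follows that $|x|\asymp t\asymp\rho$ in every channel.

Let $\lambda(t)=(\log\log t)^{7/20}$. In each channel define
$$W=M(t)\,Q(D(t),\xi)\;\theta\big(\lambda(t)(1-s^2)\big)\;\theta\Big(\frac{t-R}{2\ell}\Big)\;\theta\Big(\frac r{r_*}\Big),$$
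and let $W=0$ elsewhere. Then $W\in C_c^\infty(\mathbb R^n)$, and $W=0$ for $|x|\le R+2\ell$.

By (10), $|W|\le CMR\lambda^8/t$. For $t\le3R_1/4$ we have $MR\le16/\delta$. For larger $t$ we have $M\le64k_+^2$ and $R=(\log\log R_1)^{1/10}$. In both cases $MR\le C(\log\log t)^{1/10}$. Therefore
$$|W|\le C\,t^{-1}(\log\log t)^{29/10},$$
which proves part 1.

Where $\theta(\lambda(1-s^2))\ne1$, we have $G^{1/2}\le\exp(-\eta^4\lambda^3/16)\le(\log t)^{-3}$ for large $R$. Cross-sections of $\Omega$ have length at most $4D$. So (11) gives, for $r\ge2r_*$ and $j=0,1$,
$$\|(W-MQ)\,\partial_a^jA\|_{L^2_\xi}\le\frac{CM}{D}\big((\log t)^{-3}+\mathbf 1_{t\le R+4\ell}\big). \tag{14}$$

### Step 2. Reduction to one channel

Given the profile $g$, put
$$c_\nu(E,\omega')=(k\eta/R)^{1/2}(\sin\alpha_\nu)^{(n-2)/2}\,g_E(\cos\alpha_\nu,\omega'\sin\alpha_\nu).$$
For $v(t,\xi)$ supported in $\Omega$, define
$$Tv=\rho^{-(n-2)/2}(R_1/r)^{1/2}\,c_\nu\,v$$
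in the $\nu$-th channel, and $Tv=0$ outside the channels. Writing the Laplacian in these coordinates gives, for large $R$,
$$(H-E)Tv=T\mathcal Kv+T_1(t^{-2}v),\qquad \mathcal K=-\partial_t^2-M\partial_\xi^2-\frac1{4r^2}+W-E. \tag{15}$$
Here $T_1$ is defined like $T$, with $c_\nu$ replaced by
$$(t/\rho)^2\big(\tfrac14(n-2)(n-4)-\Delta_{\omega'}\big)c_\nu .$$

The volume element is $dx=\rho^{n-2}(r/R_1)\kappa^{-1}dt\,d\xi\,d\omega'$, and there are $O(\kappa R/\eta)$ channels. Hence $T$, $T_1$ and their $E$-derivatives are bounded from $L^2(\Omega,dt\,d\xi)$ to $L^2(\mathbb R^n)$, uniformly in $R$.

### Step 3. Propagation along the channel

For $R\le t\le3R_1/4$ we have $M\asymp\kappa^2$. In this range define
$$p=\sqrt{E-M},\qquad \Phi=kR+\int_R^tp\,dt',\qquad a=\frac{p\dot D}{M}=\frac{\eta\delta}{10}\,p\,\psi'\Big(\frac t{R_1}\Big)\frac{r^2}{R_1^2},$$
where a dot denotes $d/dt$. For $i\leq 1$ and $j\le 2$ we have $|\partial_E^i\partial_t^ja|\le C\delta R_1^{-j}$ and $|\partial_t^jD|\le CDt^{-j}$. Let
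$$v^+=e^{i\Phi}p^{-1/2}A(D(t),a,\xi),\qquad v^-=\overline{v^+}.$$
Differentiation gives $\mathcal Kv^+=e^{i\Phi}B$, where
$$B=p^{-1/2}M\mathcal L_aA-2ip^{1/2}\dot a\,\partial_aA-\Big(\partial_t^2+\frac1{4r^2}\Big)(p^{-1/2}A)+p^{-1/2}(W-MQ)A .$$
Apply (12) to the first term, (11) to the next two, and (14) to the last. This yields
$$\|B\|_{L^2_\xi}+\|\partial_EB\|_{L^2_\xi}\le C\varepsilon(t),$$
where
$$\varepsilon(t)=\frac{\delta R}{t^2}+\frac\delta{R_1}+\frac1{t^2}+\frac1{t(\log t)^2}+\kappa^2\mathbf 1_{t\le R+4\ell}.$$
The same bound holds with $t^{-2}p^{-1/2}A$ in place of $B$.

Cut the $t$-range into unit intervals $[t_0,t_0+1]$. On each of them, $\partial_E(\Phi(t)-\Phi(t_0))=O(1)$. Apply (3) to each piece with $\varphi=\pm\Phi(t_0)$, and sum. For any $E$-independent cutoff $0\le\zeta(t)\le1$ supported in $[R,3R_1/4]$, we obtain
$$\big\|\Gamma\big(T\zeta\mathcal Kv^\pm+T_1\zeta t^{-2}v^\pm\big)\big\|\le C\sum_{t_0}\varepsilon(t_0)\le C\Big(\delta+\frac1{\log R}+\ell\kappa^2\Big)=o(1).$$

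Let $\theta_1(t)=\theta(4t/R_1-1)$, which passes from $0$ to $1$ on $[R_1/2,3R_1/4]$. Take $\zeta=\theta_0-\theta_1$, and put
$$f_j^\pm=T[-\partial_t^2,\theta_j]v^\pm\qquad(j=0,1).$$
Lemma 3 gives $\Gamma\big((H-E)T\zeta v^\pm\big)=0$. With (15) and the last estimate, this yields
$$\|\Gamma f_0^\pm-\Gamma f_1^\pm\|=o(1). \tag{16}$$

### Step 4. The entrance

For $R\le t\le R+2\ell$ we have, uniformly,
$$D=\eta+o(1),\quad a=o(1),\quad p=k+o(1),\quad r/R_1=1+o(1),\quad \Phi=kt+O(\ell\kappa^2).$$
By (13), $|x|=t+O(\delta)$. Also $|\alpha-\alpha_\nu|=(1+o(1))|\xi|/(\kappa R)$. It follows that
$$f_0^\pm=\mathfrak g\,f^\pm[g]+o\big(\ell^{-1}|x|^{-(n-1)/2}\big),$$
where $\mathfrak g=G(P(\xi)/\eta)\cos\xi$ in each channel and $\mathfrak g=0$ elsewhere. All terms are supported in $R\le|x|\le R+3\ell$.

We have $0\le\mathfrak g\le1$. Where $|\xi|\le(1-\eta)\eta/2$, we have $1-(P(\xi)/\eta)^2\ge\eta$, and so $\mathfrak g\ge1-2\eta$. By the spacing of the $\alpha_\nu$, these regions cover all but a fraction $C_n\eta+o(1)$ of each sphere on which $\theta_0'(|x|)\neq0$. Thus $d^\pm=f_0^\pm-f^\pm[g]$ satisfies
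$$\|d^\pm\|_*\le\ell^{-1/2}\big(C_g\eta^{1/2}+o(1)\big).$$

Next differentiate $e^{\mp ikR}f_0^\pm$ and $e^{\mp ikR}f^\pm[g]$ in $E$. A derivative falling on the phase costs at most $C_\Lambda\ell$, and the remaining terms have norm $O(\ell^{-1/2})$. Hence
$$\|\partial_E(e^{\mp ikR}d^\pm)\|_*\le\ell^{1/2}\big(C_g+o(1)\big).$$
By (3),
$$\|\Gamma f_0^\pm-\Psi^\pm[g]\|\le C_g\eta^{1/4}+o(1). \tag{17}$$

### Step 5. Reflection by the centrifugal barrier

For $r\ge R_1/4$, put
$$\vartheta(r)=\sqrt{k^2r^2-L^2}-L\arccos\frac L{kr}-\frac\pi4,\qquad \Theta=kR+\vartheta(R_1-R).$$
With $p=\sqrt{E-L^2/r^2}$ as before, we have $\partial_r\vartheta=p$ and $\partial_k\vartheta=rp/k$. The second identity proves part 2. The first gives $\Phi=\Theta-\vartheta(r)$.

For $t\ge R_1/2$, the width $D$ is constant, so $a=0$ and $A=\chi$. With $m=e^{2i\Theta}$, we therefore have
$$v^++mv^-=2e^{i\Theta}p^{-1/2}\cos\vartheta(r)\,\chi\qquad(R_1/2\le t\le3R_1/4). \tag{18}$$

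We continue this wave past its turning point by means of a Bessel function. The function $h(r)=\sqrt{\pi r/2}\,J_L(kr)$ solves
$$-h''+(L^2-\tfrac14)r^{-2}h=Eh .$$
Since $\mathcal L_0\chi=0$, it follows that
$$\mathcal K(h\chi)=(W-MQ)h\chi\qquad(t\ge R_1/2). \tag{19}$$
We need three facts about $h$.

**(a)** For $r\ge R_1/4$, the difference $h-p^{-1/2}\cos\vartheta$ and its $r$-derivative are $O(R_1^{-1})$. Indeed, $p^{-1/2}e^{\pm i\vartheta}$ solve the equation for $h$ up to a potential that is $O(r^{-2})$ uniformly in this range. The classical asymptotics of $J_L$ show that the difference and its derivative tend to zero as $r\to\infty$. Variation of constants from infinity gives the claim.

**(b)** $\int_0^{R_1}h^2\,dr\le CR_1$. This follows from (a) and the identity
$$2Eh^2=\frac d{dr}\Big[r\big(h'^2+(E-(L^2-\tfrac14)r^{-2})h^2\big)-hh'\Big].$$

**(c)** For $2r_*\le r\le4r_*$, we have $|h|+|h'|\le CR_1^{1/2}(e/4)^L$. Here $kr\le L/2$, and we use $|J_L(u)|\le(u/2)^L/L!$ together with $2J_L'=J_{L-1}-J_{L+1}$. Since $L\geq R_1^{1/2}$, the bound is smaller than any power of $R_1^{-1}$.

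Now apply Lemma 3 with
$$f=f_1^++mf_1^-,\qquad U=2e^{i\Theta}\,T\Big(\theta_1(t)\,\theta\Big(\frac r{2r_*}\Big)h\chi\Big).$$
By (b), $\|U\|_*\le CR_1^{1/2}$. Since $\theta_1'=O(R_1^{-1})$ and $|\partial_E\Phi|+|\partial_E\Theta|\le CR_1$, we also have $\|\partial_Ef\|_*\le CR_1^{1/2}$.

By (15), (18) and (19), the difference $f-(H-E)U$ consists of four terms:

- The mismatch in the commutator with $\theta_1$ has norm $O(R_1^{-3/2})$, by (a).
- The $T_1$ term has norm $O(R_1^{-3/2})$, by (b).
- The commutator with $\theta(r/2r_*)$ has norm $O(R_1^{-3/2})$, by (c).
- The term containing $W-MQ$ has norm $O\big(R\,R_1^{-1/2}(\log R_1)^{-3}\big)$. This uses (14) and (b), with $M\le C$ and $D\asymp R_1/R$.

Their sum is $o(R_1^{-1/2})$. So (1) and (2) give
$$\|\Gamma f_1^++m(H)\Gamma f_1^-\|=o(1).$$
Together with (16) and (17), this proves (7). The proofs of Proposition 5 and Theorem 1 are complete. ∎
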